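\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\hH}{h_{\mathrm{Haar}}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}\ }

\title[Faces of Bowen Balls]{Faces of Bowen Balls and the Distribution of Periodic Torus Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study limits of periodic orbits of the diagonal group on the quotients of $\mathbf{PGL}_n(\R)$ attached to central simple algebras over $\Q$. Khayutin proved that limits of packets of maximal type with $2$-transitive Galois group have at least the fraction $1/(2(n-1))$ of the maximal entropy. For $n$ prime we replace this fraction by $1-3\exp(-cn^{1/4})$, with no condition on orders, Galois groups or ramification. A bound of the same shape holds for arbitrary collections of orbits, single orbits included, whose volume is at least a fixed power of the discriminant. In every degree, all but this much of the limit is algebraic.

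Assuming a zero-free half-plane for Hecke $L$-functions, the method gives maximal entropy for sub-packets of index $D^{o(1)}$ attached to primitive fields of any degree $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Linnik's ergodic method \cite{Linnik} shows that arithmetic objects attached to quadratic fields equidistribute because they are numerous and well separated. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV09} carried the method to higher rank. Separation of periodic torus orbits bounds the entropy of their limits from below, and measure rigidity converts entropy into a Haar component.

The known separation estimates in higher rank are far from optimal, and the fraction of the maximal entropy obtained from them tends to zero with the rank. We show that a large rank can instead be used to make this fraction tend to one.

\subsection{Periodic Torus Orbits and Packets}\label{sec:packets}
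Fix $n\ge3$, a central simple algebra $B$ of degree $n$ over $\Q$, an identification $B\otimes\R=\mathbf M_n(\R)$, and a maximal order $\Omega\subset B$. For odd $n$ every $B$ admits such an identification. Let $G=\mathbf{PGL}_n(\R)$, let $\Gamma<G$ be the image of $\Omega^\times$, and put $X=\Gamma\backslash G$. This space is compact exactly when $B$ is a division algebra. Let $m$ be its Haar probability measure, $\Diag\subset\mathbf M_n(\R)$ the diagonal algebra and $H<G$ the diagonal group. For $a\in H$ we write $h_\mu(a)$ for metric entropy and $\hH(a)=h_m(a)$.

If $\Gamma gH$ is periodic then $g^{-1}\Omega g\cap\Diag$ is an order in a totally real field of degree $n$. The discriminant of this order is the \emph{discriminant} of the orbit. A fixed Haar measure on $H$ gives each finite union $Y$ of periodic orbits a volume $\vol(Y)$ and an $H$-invariant probability measure $\mu_Y$.

Let $\mathbf G=\mathbf{PGL}_1(B)$ and let $\mathcal K<\mathbf G(\A_f)$ be the image of $\widehat\Omega^\times$. By Eichler's theorem $X=\mathbf G(\Q)\backslash\mathbf G(\A)/\mathcal K$. Let $K\subset B$ be a totally real field of degree $n$ with torus $\mathbf T<\mathbf G$, and let $g\in\mathbf G(\A)$ satisfy $g_\infty^{-1}\mathbf T(\R)g_\infty=H$. The image of $\mathbf T(\A)g$ in $X$ is a \emph{packet}. All its orbits have order $\mathcal R=K\cap g_f\widehat\Omega g_f^{-1}$, and $t\mapsto tg$ identifies it with the compact abelian group
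\[
\mathcal C=\A^\times K^\times\backslash\A_K^\times/\widehat{\mathcal R}^\times .
\]
Its volume depends only on $\mathcal R$ and equals $D^{1/2+o(1)}$, where $D$ is the discriminant \cite[Theorem 4.8]{ELMV11}.

A \emph{sub-packet} is a coset in $\mathcal C$ of a subgroup containing the image of $\mathbf T(\R)$. Its \emph{index} is the index of that subgroup. A single orbit is a sub-packet whose index is the class number of $\mathcal R$.

\subsection{Earlier Bounds}
Let $B$ be a division algebra of prime degree. By \cite[Corollary 1.7]{ELMV09}, every limit $\mu$ of collections of orbits with discriminants at most $D$ and volume at least $D^\rho$ satisfies $\mu\ge c_n\rho\, m$. The argument gives $c_n$ of order $n^{-3}$. Khayutin \cite[Theorem 1.2]{Kh} proved
\begin{equation}\label{eq:kh}
h_\mu(a)\ge\frac{\hH(a)}{2(n-1)}
\end{equation}
for limits of packets on any inner form. He assumes that the orders are maximal, that the Galois groups are $2$-transitive, and that the places where $B$ ramifies contribute $D^{o(1)}$ to the discriminant. To our knowledge these are the best published bounds for general orbits and for packets, respectively, on division algebras.

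More is known for whole packets when $B=\mathbf M_n(\Q)$. Equidistribution is proved in \cite{ELMV11} for $n=3$. The preprints \cite{OAIa,OAIb,OAIc} prove it for prime $n\ge5$, for primitive quartic fields, and for maximal orders of primitive sextic fields. See \cite{WY} for entropy bounds for imprimitive quartic fields. These results do not treat division algebras or sparse collections. The cocompact case is singled out as open in the introduction of \cite{ELMV11}.

\subsection{Main Theorem: Lower Bound on Asymptotic Entropy}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $n\ge3$ and $0<\rho\le1$, and put
\[
\varepsilon(n,\rho)=3\exp\bigl(-c\,\rho^{3/4}n^{1/4}\bigr).
\]
Let $Y_i$ be a finite union of periodic $H$-orbits of discriminant at most $D_i$, where $D_i\to\infty$ and $\vol(Y_i)\ge D_i^\rho$. Suppose that $\mu_{Y_i}$ converges weak-$*$ to a probability measure $\mu$. Then the $H$-ergodic components of $\mu$ that are algebraic and of positive entropy have total weight at least $1-\varepsilon(n,\rho)$.

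If $n$ is prime then $\mu\ge(1-\varepsilon(n,\rho))\,m$, and for all $a\in H$
\[
h_\mu(a)\ge\bigl(1-\varepsilon(n,\rho)\bigr)\,\hH(a).
\]
\end{theorem}

Every sequence of packets with $D_i\to\infty$ eventually satisfies the volume hypothesis for each $\rho<1/2$. So for prime $n$ the constant in \eqref{eq:kh} can be taken to tend to $1$, faster than any power of $n$, and all three of its arithmetic hypotheses can be dropped. When $B$ is a division algebra every limit is a probability measure.

For composite $n$ the first assertion cannot be strengthened to a Haar component in this generality, since the $Y_i$ may all lie in one periodic orbit of an intermediate group. Some error term is also expected, in view of the examples and discussion in \cite[\S1.5]{ELMV09}.

For sub-packets the class group supplies further directions, and the error can be removed conditionally. Call a number field \emph{primitive} if its only subfields are $\Q$ and itself. This is weaker than $2$-transitivity of the Galois group.

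\begin{theorem}\label{thm:sub}
Let $n\ge3$ and $\delta>0$. Let $Y_i$ be sub-packets of discriminant $D_i\to\infty$ and index at most $D_i^\delta$, attached to primitive fields $K_i$.

\emph{Zero-free Condition:} assume that for some $\beta\in[1/2,1)$, no $L$-function of a unitary Hecke character of any $K_i$ vanishes in $\Re s>\beta$.

If $\mu_{Y_i}$ converges to a probability measure $\mu$ then
\[
\mu\ge(1-Ce^{-c'/\delta})\,m,
\]
where $C,c'>0$ depend only on $n$ and $\beta$. In particular, if the index is $D_i^{o(1)}$ then $\mu=m$, and $h_\mu(a)=\hH(a)$ for all $a\in H$.
\end{theorem}

\begin{remark}
These results have the following limitations.
\begin{enumerate}
\item The constant $c$ is effective but we have not computed it. Thus Theorem \ref{thm:main} improves the constant in \eqref{eq:kh} only for large prime $n$. We do not claim that the exponent $1/4$ is optimal.
\item We work over $\Q$ with the split torus at the real place, whereas \eqref{eq:kh} also covers number fields, other places and non-split tori.
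\item Theorem \ref{thm:sub} is conditional. A zero-free half-plane for characters of finite order is proved in the preprints \cite{OAId} (over $\Q$ and $\Q(\sqrt{-3})$) and \cite{Liu} (over every number field), but we need characters of infinite order as well. Theorem \ref{thm:main} uses no $L$-functions.
\end{enumerate}
\end{remark}

\subsection{An Overview of the Proof}
\step{Separation} If two nearby points lie on different orbit segments, the nonzero entries of their displacement have product at least a negative power of $D$. The idea of using this product is Khayutin's \cite{Kh}. We bound it by a lattice determinant. This loses a constant factor but needs no hypothesis.

\step{Faces} A Bowen ball is attached to a polytope of times in $H$, which has one face for each root. Moving a face outward by one unit cuts the ball into about $e^R$ parts. If the orbit visits the zero entropy part of $\mu$ \emph{anywhere on that face}, then $e^{\epsilon R}$ parts suffice. In \cite{ELMV09,Kh} the polytope is a segment. Its faces are points, so only the average entropy is detected.

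\step{Growing a box} Suppose the zero entropy part has measure $e^{-\kappa}$. We enlarge a box of times until it separates the orbits, in such a way that all but a fraction of order $\rho/n$ of the faces meet that part. A Fourier estimate shows that locally only $O(\kappa)$ coordinates and $O(\kappa^2)$ pairs of coordinates are obstructed, and we avoid the obstructed coordinates. The estimate is akin to the low level inequalities for Boolean functions that originate in \cite{KKL}.

\step{Prime ideals} In a sub-packet every face also extends in the directions of small prime ideals. Under the Zero-free Condition these primes mix the Arakelov class group, cf.\ \cite{dB}, so nearly every face meets the zero entropy part. Hecke translates were used to control every ergodic component, by a different mechanism, in \cite{BL,SV}.

\subsection{Organization of the Paper}
In \S\ref{sec:setting} we fix notation and recall measure rigidity. In \S\ref{sec:sep} we prove the separation estimate. In \S\ref{sec:count} we count Bowen balls, and in \S\ref{sec:box} we construct the growing box. Theorem \ref{thm:main} is proved in \S\ref{sec:entropy} and Theorem \ref{thm:sub} in \S\ref{sec:sub}.

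\section{The General Setting}\label{sec:setting}

\subsection{Measure Rigidity}
The following theorem is due to Einsiedler, Katok and Lindenstrauss \cite{EKL} for $B=\mathbf M_n(\Q)$. For general $B$ see \cite[\S4]{ELMV09} and \cite{EL}.

\begin{theorem}\label{thm:rigid}
Let $\nu$ be an $H$-invariant and ergodic probability measure on $X$ with $h_\nu(a)>0$ for some $a\in H$. Then $\nu$ is algebraic: it is the invariant measure on a periodic orbit of a reductive group $G'\supset H$. If $n$ is prime then $\nu=m$.
\end{theorem}

We also use the standard fact that $h_\mu(a)$ is the integral of $h_\nu(a)$ over the $H$-ergodic decomposition of $\mu$.

\subsection{Bowen Balls and Their Faces}
Write $[n]=\{1,\dots,n\}$. We identify $G$ with the matrices of determinant $\pm1$ modulo sign, and an element near the identity with its representative near the identity matrix. Let $\|\cdot\|$ be the largest absolute value of an entry, and let $U_\eta=\{g\in G:\|g-1\|\le\eta\}$.

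A pair $(X_0,\eta)$ is \emph{admissible} if $X_0\subset X$ is compact, $0<\eta\le1/(10n)$, and $g\mapsto xg$ is injective on $U_\eta$ for each $x\in X_0$. The definitions below depend on an admissible pair and on a unit of time $R\ge1$. For $t\in\Z^n$ let $a_t\in H$ be the class of $\operatorname{diag}(e^{-Rt_1},\dots,e^{-Rt_n})$, so that
\[
(a_t^{-1}ga_t)_{ij}=e^{R(t_i-t_j)}g_{ij}.
\]

\begin{definition}
A \emph{resolution} is an array $\tau=(\tau_{ij})_{i\ne j}$ of positive integers with $\tau_{ij}<\tau_{ik}+\tau_{kj}$ for distinct $i,j,k$. Its \emph{Bowen ball} and its \emph{faces} are
\begin{align*}
V(\tau)&=\{g:\ |g_{ii}-1|\le\eta e^{-R},\ \ |g_{ij}|\le\eta e^{-R\tau_{ij}}\text{ for } i\ne j\},\\
\Phi_{ij}(\tau)&=\{t\in\Z^n:\ t_i-t_j=\tau_{ij},\ \ t_k-t_h\le\tau_{kh}\text{ for all }k\ne h\}.
\end{align*}
A \emph{box} is a resolution $\tau_{ij}=r_i-l_j$, where $l_k,r_k$ are integers with $\max l_k<\min r_k$. Its \emph{perimeter} is $\sum_k(r_k-l_k)$.
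\end{definition}

If $t\in\Phi_{ij}(\tau)$ then $a_t^{-1}V(\tau)a_t\subset U_\eta$. For a box, $t\in\Phi_{ij}(\tau)$ whenever
\begin{equation}\label{eq:face}
t_i-t_j=r_i-l_j\qquad\text{and}\qquad l_k\le t_k-t_j+l_j\le r_k\ \text{ for all }k.
\end{equation}

\section{Separation of Periodic Orbits}\label{sec:sep}

The first lemma and its proof are from \cite{BST}.

\begin{lemma}\label{lem:minima}
Let $\mathcal R\subset\Diag$ be an order of discriminant at most $D$ in a field $K$ of degree $n$. Then $\mathcal R$ contains $n$ linearly independent elements of size $\|\cdot\|\ll_nD^{1/n}$.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_n$ realize the successive minima $\lambda_1\le\dots\le\lambda_n$, so $\prod\lambda_k\ll D^{1/2}$. Let $\phi\colon K\to\Q$ be a nonzero linear form vanishing on $v_1,\dots,v_{n-1}$. Since $K$ is a field, the pairing $\phi(xy)$ is nondegenerate. Hence there is a permutation $\sigma$ with $\phi(v_kv_{\sigma k})\ne0$ for all $k$. Then $\lambda_n\le\|v_kv_{\sigma k}\|\le\lambda_k\lambda_{\sigma k}$, and multiplying over $k$ gives $\lambda_n^n\ll D$.
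\end{proof}

\begin{proposition}\label{prop:sep}
Let $x\in X_0$ and let $g\in U_\eta$ be non-diagonal. Suppose that $xH$ and $xgH$ are periodic of discriminant at most $D$. Put $\Sigma=\{(i,j):g_{ij}\ne0\}$.
\begin{enumerate}
\item Every row and every column of $\Sigma$ has the same number $d\ge2$ of elements, and
\[
\prod_{(i,j)\in\Sigma}|g_{ij}|\gg_{X_0}D^{-2d}.
\]
\item If the field of $xH$ is primitive and $\emptyset\ne I\subsetneq[n]$, then some $(i,j)\in\Sigma$ has $i\in I$ and $j\notin I$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $x=\Gamma g_0$ and $\Omega_x=g_0^{-1}\Omega g_0$. The two orders are $\mathcal R=\Omega_x\cap\Diag$ and $\mathcal R'=g^{-1}\Omega_xg\cap\Diag$. Let $K,K'$ be their fields. For $\alpha\in\mathcal R$ and $\alpha'\in\mathcal R'$, the matrix $\alpha g\alpha'=(\alpha_ig_{ij}\alpha'_j)_{i,j}$ lies in the lattice $\Omega_xg$.

Let $E\subset\Q\Omega_xg$ be the $\Q$-span of these matrices. Then $E\otimes\R$ is the space of matrices supported on $\Sigma$. Also $E$ is a left vector space over $K$ and a right vector space over $K'$, of dimension $d=|\Sigma|/n$ over each. So $E\otimes\R$ is free of rank $d$ over $\Diag$ on either side, which means that each row and column of $\Sigma$ has $d$ elements. As $\Sigma$ strictly contains the diagonal, $d\ge2$.

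By Lemma \ref{lem:minima}, $E$ has a basis of $nd$ matrices $\alpha g\alpha'\in\Omega_xg$ with $\|\alpha\|,\|\alpha'\|\ll D^{1/n}$. Their determinant in the coordinates $\Sigma$ is $\ll D^{2d}\prod_\Sigma|g_{ij}|$. It is also the covolume of a sublattice of $\Omega_xg$, a lattice whose nonzero vectors have length $\gg_{X_0}1$. By Minkowski's theorem it is $\gg_{X_0}1$. This proves (1).

Suppose that (2) fails for $I$. The $d|I|$ elements in the rows $I$ then fill the columns $I$, so $g$ commutes with the diagonal idempotent supported on $I$. The subfield $K\cap gK'g^{-1}$ of $K$ has real span $\Diag\cap g\,\Diag\, g^{-1}$, which contains this idempotent. Hence the subfield is not $\Q$. It is not $K$ either, because a non-diagonal element of $U_\eta$ does not normalize $\Diag$.
\end{proof}

We say that $\tau$ \emph{separates} $Y$ if the conditions $x\in Y\cap X_0$, $g\in V(\tau)$ and $xg\in Y$ imply $g\in H$.

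\begin{corollary}\label{cor:sep}
Let $Y$ be a union of periodic orbits of discriminant at most $D$, where $D$ is large in terms of $X_0$. Put $L=(\log D)/R$. Then $\tau$ separates $Y$ in each of the following cases.
\begin{enumerate}
\item $\tau$ is a box of perimeter at least $5L$.
\item The fields of $Y$ are primitive, and for some $\emptyset\ne I\subsetneq[n]$ we have $\tau_{ij}\ge(2n+1)L$ whenever $i\in I$ and $j\notin I$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $g\in V(\tau)$ be a non-diagonal displacement. In case (1), each row and column of $\Sigma$ has $d-1$ off-diagonal elements. The sum of $\tau_{ij}$ over these is $d-1$ times the perimeter, so $\prod_\Sigma|g_{ij}|\le2^nD^{-5(d-1)}$. In case (2), $\prod_\Sigma|g_{ij}|\le2^nD^{-2n-1}$. Both bounds are at most $2^nD^{-2d-1}$, contradicting Proposition \ref{prop:sep}(1).
\end{proof}

\section{Counting Bowen Balls}\label{sec:count}

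\subsection{Tubes and Zero Entropy}
A Borel subset of $X_0$ is an \emph{$(i,j)$-tube} if any two of its points satisfy $x'=xg$ for some $g\in U_\eta$ with $|g_{ij}|\le\eta e^{-R}$. The next lemma is standard. We include a proof because $X$ need not be compact.

\begin{lemma}\label{lem:tubes}
Let $\mu$ be an $H$-invariant probability measure and let $1\neq a\in H$ have positive entries $a_1,\dots,a_n$. Suppose that the ergodic components $\nu$ of $\mu$ with $h_\nu(a)=0$ have total weight $z>0$.

For every $\epsilon>0$ there is an admissible pair $(X_0,\eta)$ with the following property. For all large $R$ there is a Borel set $Z\subset X_0$ with $\mu(\operatorname{int}Z)>z/2$ which is a disjoint union of at most $e^{\epsilon R}$ sets, each an $(i,j)$-tube for all $(i,j)$ with $a_i\ne a_j$.
\end{lemma}
\begin{proof}
Let $\nu$ now denote the normalized integral of these components. Then $h_\nu(a)=0$ and $\nu\le\mu/z$. Put $U'_\eta=U_\eta\cup aU_\eta a^{-1}\cup a^{-1}U_\eta a$. Cutting into cubes whose side is a small multiple of $\eta$, we write $U'_\eta$ as a union of $C_a$ sets $E$ with $E^{-1}E\subset U_\eta$. The number $C_a$ is independent of $\eta$.

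Let $0<\gamma<1$. Choose a compact $X_0$ with $\mu$-null boundary and $\nu(X_0)>1-\gamma/10$. Choose $\eta\le 1/(10n)$ so that $g\mapsto xg$ is injective on $U'_\eta$ for $x\in X_0$. Let $\mathcal P$ be a finite partition with $\mu$-null boundaries, consisting of $X\setminus X_0$ and of sets $x_0E$ with $E^{-1}E\subset U_\eta$.

Let $\lambda$ be the least nonzero value of $|\log(a_i/a_j)|$ and put $T=\lceil R/\lambda\rceil$. The partition of $X$ by the $\mathcal P$-itinerary of $(xa^s)_{|s|\le T}$ has $\nu$-entropy $o(T)$. Let $Z$ be the union of those atoms that lie in $X_0$, have $\nu$-measure at least $e^{-\gamma T}$, and are outside $X_0$ at no more than $\gamma(2T+1)$ of the times $s$. By Markov's inequality $\nu(Z)\ge0.7$ for large $R$. Also $\mu(\partial Z)=0$, so $\mu(\operatorname{int}Z)>z/2$.

Write one of these atoms as $x_0E$. By induction on $|s|$ we cut $E$ into parts $E'$ with $a^{-s}E'^{-1}E'a^s\subset U_\eta$ for $|s|\le T$. At each step the induction hypothesis places this set in $U'_\eta$. If the atom is inside $X_0$ at time $s$, then any two of its points differ at that time by an element of $U_\eta$, and injectivity gives the claim with no cutting. Otherwise fix $g_0\in E'$ and cut into $C_a$ parts according to the position of $a^{-s}g_0^{-1}ga^s$ in $U'_\eta$.

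The resulting sets are the required tubes, since $\lambda T\ge R$. Their number is at most $e^{\gamma T}C_a^{\gamma(2T+1)}$. This is at most $e^{\epsilon R}$ if $\gamma$ was chosen small in terms of $a$ and $\epsilon$.
\end{proof}

\subsection{Plans}
\begin{definition}
A \emph{plan} is a finite sequence of resolutions $\tau^0,\tau^1,\dots$ with $\tau^0_{ij}=1$ and $\tau^{s+1}_{ij}\le\tau^s_{ij}+1$, together with the following data. A \emph{move} is a triple $(s,i,j)$ with $\tau_{ij}^{s+1}=\tau^s_{ij}+1$. To each move is attached a measure $\omega$, which is either zero or a finitely supported probability measure on $\Phi_{ij}(\tau^s)$.
\end{definition}

Let $Z\subset X_0$ and $W\subset Y\cap X_0$ be Borel sets, let $\theta>0$, and let $\Pi$ be a finite set of Borel maps $W\to X$. A move is \emph{served} at $x\in W$ if
\[
\omega\{t:\ \pi(x)a_t\in Z\text{ for some }\pi\in\Pi\}\ge\theta .
\]
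A \emph{chart} is a subset $x_0E\subset W$, with $E^{-1}E\subset V(\tau^0)$, on which every $\pi\in\Pi$ has the form $x_0g\mapsto y_0g$. For Theorem \ref{thm:main} only $\Pi=\{\mathrm{id}\}$ is needed. In that case $W$ is a union of $O_{X_0,\eta,R}(1)$ charts.

\begin{proposition}\label{prop:count}
Let $0<\epsilon,\theta\le1$, and let $R$ be large in terms of $\epsilon$, $\theta$ and $|\Pi|$. Consider a plan with $N$ moves whose last resolution separates $Y$. Let $Z$ be a disjoint union of at most $e^{\epsilon R}$ sets, each an $(i,j)$-tube for every $(i,j)$ occurring in a move. Suppose that $W$ is a union of $N_0$ charts, and that at each $x\in W$ at most $b$ moves are unserved. Then
\[
\mu_Y(W)\ll_n\frac{N_0\,e^{R(b+3\epsilon N)}}{\vol(Y)}.
\]
\end{proposition}
\begin{proof}
\step{Choosing witnesses} For each move with $\omega\ne0$ draw $r=\lceil\theta^{-1}\log(2/\epsilon)\rceil$ independent samples from $\omega$. A \emph{witness} for the move at $x$ is a pair $(\pi,t)$, with $t$ one of these samples, such that $\pi(x)a_t\in Z$. A served move has no witness with probability at most $\epsilon/2$.

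By Markov's inequality and Fubini's theorem we can fix the samples so that the following holds on a subset $W'\subset W$ of at least half the measure: at most $b+\epsilon N$ moves have no witness. Partition $W'$ by the chart and by recording, for each move, the first witness or the absence of one. This gives at most $N_0(r|\Pi|+1)^N$ parts.

We refine each part so that, after step $s$, all pieces have the form $x_0E$ with $E^{-1}E\subset V(\tau^s)$. Assume this holds for $\tau=\tau^s$ and consider a move $(s,i,j)$. For $g,g'\in E$ put $u=g^{-1}g'$. We must arrange that
\begin{equation}\label{eq:goal}
|u_{ij}|\le\eta e^{-R(\tau_{ij}+1)}.
\end{equation}

\step{Moves with a witness} Let $(\pi,t)$ be the witness. Cut the piece according to the tube containing $\pi(x)a_t$, which gives at most $e^{\epsilon R}$ parts. For $x=x_0g$ and $x'=x_0g'$ we have
\[
\pi(x')a_t=\pi(x)a_t\cdot a_t^{-1}ua_t,\qquad a_t^{-1}ua_t\in U_\eta .
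\]
If the two points lie in one tube, admissibility shows that $a_t^{-1}ua_t$ is the displacement in the definition of a tube. So its $(i,j)$ entry is at most $\eta e^{-R}$. Since $t_i-t_j=\tau_{ij}$, this is \eqref{eq:goal}.

\step{Moves without a witness} Fix $g_0\in E$ and put $h=g_0^{-1}g$ and $h'=g_0^{-1}g'=hu$. Then $h,h',u\in V(\tau)$ and
\[
h'_{ij}-h_{ij}-u_{ij}=(h_{ii}-1)u_{ij}+h_{ij}(u_{jj}-1)+\sum_{k\ne i,j}h_{ik}u_{kj}.
\]
As $\tau_{ik}+\tau_{kj}\ge\tau_{ij}+1$, the right side is at most $n\eta^2e^{-R(\tau_{ij}+1)}$ in absolute value. Cut the range of $h_{ij}$ into at most $5e^R$ intervals of length $\frac12\eta e^{-R(\tau_{ij}+1)}$. On each resulting part \eqref{eq:goal} holds, because $n\eta\le1/10$.

\step{Conclusion} The final number of pieces is at most
\[
N_0\bigl(5(r|\Pi|+1)\bigr)^Ne^{\epsilon RN}e^{R(b+\epsilon N)}\le N_0e^{R(b+3\epsilon N)}
\]
for large $R$. By separation each piece lies in a set $x(H\cap U_\eta)$, whose measure is $O_n(1/\vol(Y))$.
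\end{proof}

\section{Growing a Box}\label{sec:box}
In this section $\mu$ is any $H$-invariant probability measure on $X$, $Z$ is a Borel set, and $\Pi=\{\mathrm{id}\}$. Only the measure preserving action $x\mapsto xa_t$ of $\Z^n$ is used. \emph{All implied constants in this section are absolute.}

\subsection{Regular Points}
Let $T_tf(x)=f(xa_t)$, and let $e_1,\dots,e_n$ be the standard basis of $\Z^n$. Given an integer $\ell\ge1$, define for $v\in\Z^n$ and $S\subset[n]$
\[
A_v=\frac1{2\ell+1}\sum_{|w|\le\ell}T_{wv},\qquad M_S=\prod_{k\in S}\frac{2+A_{e_k}}3 .
\]
For distinct $i,j\in S$ and $s\in\Z$ put
\[
P_i^s=T_{se_i}M_{S\setminus\{i\}},\qquad F_{ij}^s=T_{se_i-8\ell e_j}\,A_{e_i+e_j}\,M_{S\setminus\{i,j\}} .
\]
Each of these operators is an average of the $T_t$ against a finitely supported probability measure.

\begin{definition}
Let $\Lambda\ge20$ be an integer and let $\kappa\ge1$. A point $x\in Z$ is \emph{$(S,\ell,\Lambda,\kappa)$-regular} if there are a vector $v\in\Z^n$ supported on $S$ with all $|v_k|\le\ell$, and sets $J\subset J'\subset S$ with
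\[
|J|\le C_1\kappa,\qquad|J'|\le C_1\Lambda^2\kappa,
\]
such that the following holds, with $s$ ranging over $0\le s\le\Lambda\ell$.
\begin{enumerate}
\item[(R1)] $P_i^s1_Z(xa_v)<e^{-\kappa}/16$ for at most $C_1\Lambda^3\kappa\ell$ pairs $(i,s)$ with $i\in S$.
\item[(R2)] $F_{ij}^s1_Z(xa_v)<e^{-\kappa}/16$ for at most $C_1\Lambda^3\kappa^2\ell$ triples $(i,j,s)$ with $i\in S\setminus J'$, $j\in S\setminus J$ and $i\ne j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
For a suitable absolute constant $C_1$, the points of $Z$ that are not $(S,\ell,\Lambda,\kappa)$-regular have measure less than $e^{-\kappa}$.
\end{lemma}
\begin{proof}
Suppose that the set $Z_0$ of these points has measure at least $e^{-\kappa}$. Put $f=1_{Z_0}$ and $\psi=M_Sf$. We will find a regular point in $Z_0$.

\step{The spectrum of $\psi$} Write $e(\xi)=e^{2\pi i\xi}$. For $\xi\in\R/\Z$, at distance $|\xi|$ from $0$, put
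\[
\varphi(\xi)=\frac1{2\ell+1}\sum_{|w|\le\ell}e(w\xi),\qquad\lambda(\xi)=\frac{2+\varphi(\xi)}3,\qquad u(\xi)=\min(1,\ell|\xi|).
\]
Then $\varphi$ is real, $|\varphi|\le1$ and $1-\varphi\asymp u^2$. Hence $1/3\le\lambda\le e^{-c_1u^2}$ for an absolute $c_1>0$. Also $|e(s\xi)-1|\ll(1+|s|/\ell)u(\xi)$. For $\xi\in(\R/\Z)^n$ write $\varphi_k,\lambda_k,u_k$ for the values at $\xi_k$.

Let $\sigma$ be the spectral measure of $f$, which has mass $\mu(Z_0)$. Define the probability measure
\[
d\sigma'=\|\psi\|_2^{-2}\prod_{k\in S}\lambda_k^2\,d\sigma,
\]
and put $\mathcal N=\sum_{k\in S}u_k^2$. Since $\|\psi\|_2\ge\int\psi\,d\mu=\mu(Z_0)$, we have
\[
\int e^{2c_1\mathcal N}d\sigma'\le\frac{\mu(Z_0)}{\|\psi\|_2^2}\le e^\kappa .
\]
Therefore
\begin{equation}\label{eq:moments}
\int\mathcal N\,d\sigma'\ll\kappa,\qquad\int\mathcal N^2\,d\sigma'\ll\kappa^2 .
\end{equation}

\step{First and second differences} Put $q_i^s=A_{e_i}P_i^sf$ and $s'=-8\ell$. Define
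\[
\Delta_{ij}^s=F_{ij}^sf-q_i^s-q_j^{s'}+\psi .
\]
Since $\lambda\ge1/3$, each of these functions is obtained from $\psi$ by a bounded Fourier multiplier. For $0\le s\le\Lambda\ell$ we have the following multipliers:
\begin{align*}
P_i^sf-\psi&:\quad(e(s\xi_i)-\lambda_i)/\lambda_i\ll\Lambda u_i,\\
q_i^0-\psi&:\quad(\varphi_i-\lambda_i)/\lambda_i\ll u_i,\\
q_j^{s'}-\psi&:\quad(e(s'\xi_j)\varphi_j-\lambda_j)/\lambda_j\ll u_j,\\
q_i^{s+1}-q_i^s&:\quad e(s\xi_i)(e(\xi_i)-1)\varphi_i/\lambda_i\ll u_i/\ell .
\end{align*}
The last bound follows from $|(e(\xi)-1)\varphi(\xi)|=|e((2\ell+1)\xi)-1|/(2\ell+1)$. The multiplier of $\Delta_{ij}^s$ is $(\lambda_i\lambda_j)^{-1}$ times
\[
e(s\xi_i+s'\xi_j)\bigl(\varphi(\xi_i+\xi_j)-\varphi_i\varphi_j\bigr)+\bigl(e(s\xi_i)\varphi_i-\lambda_i\bigr)\bigl(e(s'\xi_j)\varphi_j-\lambda_j\bigr).
\]
This is $O(\Lambda u_iu_j)$, because
\[
\varphi(\xi_i+\xi_j)-\varphi_i\varphi_j=\frac1{2\ell+1}\sum_{|w|\le\ell}(e(w\xi_i)-1)(e(w\xi_j)-1)-(\varphi_i-1)(\varphi_j-1).
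\]
Put $q_i^*=\max_{0\le s\le\Lambda\ell}|q_i^s-\psi|$, and bound it by $|q_i^0-\psi|+\sum_s|q_i^{s+1}-q_i^s|$. By \eqref{eq:moments}, uniformly in $s$,
\begin{align*}
\sum_j\|q_j^{s'}-\psi\|_2^2&\ll\kappa\|\psi\|_2^2,&
\sum_i\|q_i^*\|_2^2&\ll\Lambda^2\kappa\|\psi\|_2^2,\\
\sum_i\|P_i^sf-\psi\|_2^2&\ll\Lambda^2\kappa\|\psi\|_2^2,&
\sum_{i\ne j}\|\Delta_{ij}^s\|_2^2&\ll\Lambda^2\kappa^2\|\psi\|_2^2 .
\end{align*}

\step{Choosing a point} Pick $y$ at random with law $\psi^2\,d\mu/\|\psi\|_2^2$. Call a function $h$ \emph{large} if $|h(y)|>\psi(y)/4$. This has probability at most $16\|h\|_2^2/\|\psi\|_2^2$. Let $J$ be the set of $j$ for which $q_j^{s'}-\psi$ is large. Let $J'$ be the union of $J$ and the set of $i$ for which $q_i^*$ is large.

The expectations of $|J|$, of $|J'|$, of the number of large $P_i^sf-\psi$, and of the number of large $\Delta^s_{ij}$ are respectively
\[
O(\kappa),\qquad O(\Lambda^2\kappa),\qquad O(\Lambda^3\kappa\ell),\qquad O(\Lambda^3\kappa^2\ell).
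\]
The probability that $\psi(y)<\mu(Z_0)/4$ is at most $1/16$. So there is a $y$ with $\psi(y)\ge e^{-\kappa}/4$ at which all four quantities are at most ten times their expectations.

If $P_i^sf-\psi$ is not large then $P_i^sf(y)\ge\psi(y)/4$. If $i\notin J'$, $j\notin J$ and $\Delta_{ij}^s$ is not large, then at $y$
\[
F_{ij}^sf=\psi+(q_i^s-\psi)+(q_j^{s'}-\psi)+\Delta_{ij}^s\ge\psi/4 .
\]
Finally, $\psi(y)>0$ implies $y=xa_v$ with $x\in Z_0$ and $v$ as in the definition. Since $1_Z\ge f$, the point $x$ is regular if $C_1$ is large enough. This is a contradiction.
\end{proof}

\subsection{Construction of the Plan}

\begin{proposition}\label{prop:plan}
There is an absolute constant $c_0>0$ with the following property. Let $0<\rho\le1$ and $\kappa\ge1$ satisfy $\kappa^4\le c_0\rho^3n$. Then there are $\theta,C_3>0$, depending only on $n,\rho,\kappa$, such that for every $L\ge C_3$ there is a family of at most $L^{C_3}$ plans satisfying the following.
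\begin{enumerate}
\item Each plan has at most $40nL$ moves and ends in a box of perimeter at least $5L$.
\item If $\mu(Z)\ge e^{-\kappa}$ then for at least half of the points $x\in Z$, by measure, some plan in the family has at most $\rho L/2$ moves unserved at $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Lambda\ge20$ be an integer with $\Lambda\ll\kappa/\rho$, to be fixed at the end. Let $\ell$ be the power of $2$ with
\[
20L\le n\Lambda\ell<40L .
\]
For $1\le q\le q_0=\lceil\log_2n\rceil$ put $\ell_q=2^{-q}\ell$ and $\kappa_q=\kappa+q+2$. The $\ell_q$ are integers when $L$ is large. Put $b_0=C_1(\kappa+3)$ and $\kappa'=\kappa+b_0+4$.

If $c_0$ is small then $n$ is large, all $\kappa_q\le n$, and $C_1\Lambda^2(\kappa+3)\le n/2$. Let $\theta$ be the least of the numbers $e^{-\kappa_q}/16$ and $e^{-\kappa'}/16$.

\step{The good points} Discard from $Z$ the points that fail one of the following conditions.
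\begin{enumerate}
\item[(a)] $x$ is $([n],\ell_q,20,\kappa_q)$-regular for every $q$.
\item[(b)] $x$ is $([n],\ell,\Lambda,\kappa+3)$-regular.
\item[(c)] The proportion of sets $S\subset[n]$ for which $x$ is not $(S,\ell,\Lambda,\kappa')$-regular is less than $2^{-b_0-1}$.
\end{enumerate}
By Lemma \ref{lem:regular} and Markov's inequality, the discarded measure is at most
\[
\sum_qe^{-\kappa_q}+e^{-\kappa-3}+2^{b_0+1}e^{-\kappa'}<e^{-\kappa}/2 .
\]
Fix a remaining point $x$. All the resolutions in its plan will be boxes.

\step{Measures on faces} Suppose that $x$ is regular with $S=[n]$, scale $\tilde\ell$ and vector $v$. Then $F_{ij}^s1_Z(xa_v)=\int1_Z(xa_t)\,d\omega(t)$ for a probability measure $\omega$ supported on the vectors
\[
t=v+se_i-8\tilde\ell e_j+w(e_i+e_j)+\sum_{k\ne i,j}w_ke_k,\qquad|w|,|w_k|\le\tilde\ell .
\]
These vectors satisfy
\begin{equation}\label{eq:support}
t_i-t_j=s+8\tilde\ell+v_i-v_j,\qquad4\tilde\ell\le t_k-t_j\le12\tilde\ell\quad(k\ne i,j).
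\end{equation}

\step{First stage: a small cube} In this stage all $l_k=0$. Increase all the $r_k$ from $1$ to $12\ell_{q_0}$, using zero measures. This takes at most $12n^2\ell_{q_0}\le12n\ell$ moves.

Next, for $q=q_0,\dots,1$ in turn, increase the $r_i$ one after another, by unit steps, from $12\ell_q$ to $24\ell_q$. Let $v,J,J'$ be given by (a) for this $q$. To the move $(i,j)$ made when $r_i=r$ attach the measure above, with $\tilde\ell=\ell_q$ and
\[
s=r-8\ell_q-v_i+v_j\in[0,20\ell_q].
\]
By \eqref{eq:support} and \eqref{eq:face} this measure is supported on the correct face. For fixed $(i,j)$, different moves have different $s$.

There are $O(n\kappa_q\ell_q)$ moves with $i\in J'$ or $j\in J$. By (R2), only $O(\kappa_q^2\ell_q)$ of the others are unserved. Summing over $q$, we reach the box $l_k=0$, $r_k=12\ell$ with $O(n\kappa\ell)$ unserved moves.

\step{Second stage: the unobstructed coordinates} Now let $v,J,J'$ be given by (b), so $|J|\le b_0$ and $|J'|\le n/2$. For a uniformly random $S\subset[n]$, the events $S\cap J=\emptyset$ and $|S\setminus J'|\ge n/4$ are independent. Their probabilities are at least $2^{-b_0}$ and $1/2$. By (c) we can choose $S$ in both events so that $x$ is $(S,\ell,\Lambda,\kappa')$-regular, with vector $v'$ say. Put $I=S\setminus J'$.

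Replace $l_j$ by $4\ell$ for every $j\in J$. This only lowers the resolution and involves no moves. Then increase the $r_i$ with $i\in I$ one after another, by unit steps, from $12\ell$ to $\Lambda\ell$. Consider the move $(i,j)$ made when $r_i=r$.

If $j\notin J$, attach the measure of $F^s_{ij}$ coming from (b), with $s=r-8\ell-v_i+v_j\in[0,\Lambda\ell]$. Here $l_j=0$ and $[4\ell,12\ell]\subset[l_k,r_k]$ for all $k$. So \eqref{eq:support} and \eqref{eq:face} again place the measure on the face. By (R2), $O(\Lambda^3\kappa^2\ell)$ such moves are unserved.

If $j\in J$, attach the measure that computes $P_i^s1_Z(xa_{v'})$ for the set $S$, with $s=r-4\ell-v'_i\in[0,\Lambda\ell]$. On its support
\[
t_i=r-4\ell,\qquad t_k=0\ \ (k\notin S),\qquad|t_k|\le2\ell\ \ (k\in S\setminus\{i\}).
\]
Since $S\cap J=\emptyset$, we have $t_j=0$ and $l_j=4\ell$, and $l_k=0$ for $k\in S$. So \eqref{eq:face} holds. By (R1), at most $|J|\,C_1\Lambda^3\kappa'\ell\ll\Lambda^3\kappa^2\ell$ such moves are unserved.

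\step{Conclusion} The final perimeter is at least $|I|\Lambda\ell\ge5L$. The number of moves is at most $n^2\Lambda\ell\le40nL$. The plan is determined by $q_0+2$ vectors in $[-\ell,\ell]^n$ and three subsets of $[n]$, so at most $L^{C_3}$ plans arise. The number of unserved moves is at most
\[
C_2\Bigl(\frac\kappa\Lambda+\frac{\Lambda^2\kappa^2}n\Bigr)L
\]
for an absolute constant $C_2$. Take $\Lambda=\max(20,\lceil4C_2\kappa/\rho\rceil)$. The first term is then at most $\rho L/4$. The second is $O(\kappa^4L/(\rho^2n))$, which is at most $\rho L/4$ if $c_0$ is small.
\end{proof}

\section{Lower Bound for Asymptotic Entropy}\label{sec:entropy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $c=c_0^{1/4}$ and $\kappa=c\rho^{3/4}n^{1/4}$. Fix $a\in H$ with distinct positive entries. Let $z$ be the total weight of the ergodic components $\nu$ of $\mu$ with $h_\nu(a)=0$. By Theorem \ref{thm:rigid} and the affinity of entropy, it suffices to prove $z\le3e^{-\kappa}$. Suppose otherwise. Then $\kappa>1$, and Proposition \ref{prop:plan} provides $\theta$ and $C_3$.

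Put $\epsilon=\rho/(500n)$. Take $(X_0,\eta)$ from Lemma \ref{lem:tubes}. Fix $R$ large enough for that lemma and for Proposition \ref{prop:count}, and let $Z$ be the resulting set. Let $Y=Y_i$ and $D=D_i$ with $i$ large. Then $\mu_Y(Z)>z/2>e^{-\kappa}$.

Apply Proposition \ref{prop:plan} to $\mu_Y$, with $L=(\log D)/R$. By the pigeonhole principle there are a single plan and a set $W\subset Y\cap Z$, with
\[
\mu_Y(W)\ge\tfrac12e^{-\kappa}L^{-C_3},
\]
such that at most $\rho L/2$ moves are unserved at each point of $W$. The last box of this plan separates $Y$, by Corollary \ref{cor:sep}(1). Proposition \ref{prop:count} gives
\[
\mu_Y(W)\ll D^{\rho/2+120n\epsilon-\rho}\le D^{-\rho/4},
\]
with an implied constant independent of $i$. The two bounds are incompatible for large $i$.
\end{proof}

In other words, orbits that are far from equidistributed are rare.

\begin{corollary}
Let $B$ be a division algebra of prime degree $n\ge3$, let $f\colon X\to[0,1]$ be continuous, and let $\varepsilon'>\varepsilon(n,\rho)$. For large $D$, the periodic orbits $xH$ of discriminant at most $D$ with $|\mu_{xH}(f)-m(f)|\ge\varepsilon'$ have total volume at most $2D^\rho$.
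\end{corollary}
\begin{proof}
Otherwise, along a sequence $D\to\infty$, the orbits whose deviation has one fixed sign contain a finite collection of volume at least $D^\rho$. A limit $\mu$ of these collections has $|\mu(f)-m(f)|\ge\varepsilon'$. But $\mu\ge(1-\varepsilon(n,\rho))m$ implies $|\mu(f)-m(f)|\le\varepsilon(n,\rho)$.
\end{proof}

\section{Rigidity of Limit Measures for Sub-packets}\label{sec:sub}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
We may assume $\delta\le1/10$, by enlarging $C$. For $\emptyset\ne I\subsetneq[n]$ let $a^I\in H$ have entry $2$ at the positions in $I$ and entry $1$ elsewhere.

Every ergodic $\nu\ne m$ has $h_\nu(a^I)=0$ for some $I$. Indeed, if $\nu$ has positive entropy then Theorem \ref{thm:rigid} applies. The Lie algebra of $G'$ is block diagonal with at least two blocks, and $a^I$ centralizes it when $I$ is a block. So it suffices to fix $I$ and to bound the weight $z>0$ of the components with $h_\nu(a^I)=0$.

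Let $k$ be the least integer with $2^k\ge160n^3/z^2$, and put $\epsilon=1/(30n^3)$. Apply Lemma \ref{lem:tubes} to $a^I$. Fix $R$ large enough for that lemma and for Proposition \ref{prop:count} with $\theta=1$ and $|\Pi|\le2^k$. Choose $f\in C_c^\infty(X)$ with $0\le f\le1_Z$ and $\int f\,d\mu>z/2$.

From now on we suppress the index of the sequence, and $o(1)$ refers to $D\to\infty$. After changing $g$ in \S\ref{sec:packets}, we may identify $Y$ with a subgroup $\mathcal C'\le\mathcal C$ and $\mu_Y$ with its Haar measure. For large $D$ we have $\vol(Y)\ge D^{1/3}$.

\step{Small primes} A character $\chi$ of $\mathcal C$ is a unitary Hecke character whose conductor has norm $D^{O(1)}$. It is trivial on $\A^\times$, so $L(s,\chi)$ is entire unless $\chi=1$. Let $|\chi_\infty|$ be the norm of its differential along $H$.

Fix a smooth function $w\ge0$ of integral $1$ supported in $[1,2]$, and put $P=D^{2\delta/(1-\beta)}$. The Zero-free Condition and the explicit formula \cite[Chapter 5]{IK} give, for $|\chi_\infty|\le D$,
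\[
\sum_{\mathfrak p\nmid D}\chi(\mathfrak p)\,w(N\mathfrak p/P)\log N\mathfrak p=1_{\chi=1}P+O(P^\beta\log D).
\]
Let $\varpi$ be the probability measure on the primes $\mathfrak p\nmid D$ with class in $\mathcal C'$ that is proportional to these weights. Average the formula over the extensions to $\mathcal C$ of a character of $\mathcal C'$. Since $[\mathcal C:\mathcal C']P^{\beta-1}\le D^{-\delta}$, we obtain $\widehat\varpi(\chi)=o(1)$, uniformly for nontrivial characters $\chi$ of $\mathcal C'$ with $|\chi_\infty|\le D$.

\step{Covering by translates} Choose $\mathfrak p_1,\dots,\mathfrak p_k$ independently with law $\varpi$. For $S\subset[k]$ let $c_S$ be the product of idelic uniformizers at the $\mathfrak p_h$ with $h\in S$. Put $\bar f(x)=2^{-k}\sum_Sf(c_Sx)$ on $\mathcal C'$.

As $f$ is smooth, $\sum_\chi|\chi_\infty|^2|\widehat f(\chi)|^2=O(1)$. Hence
\[
\mathbb E\,\|\bar f-\mu_Y(f)\|_2^2=\sum_{\chi\ne1}|\widehat f(\chi)|^2\Bigl(\frac{1+\Re\widehat\varpi(\chi)}2\Bigr)^k\le2^{-k}\mu_Y(f)+o(1).
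\]
By Chebyshev's inequality we can fix the primes so that the set
\[
\mathcal E=\{x\in Y:\ c_Sx\notin Z\text{ for all }S\subset[k]\}
\]
has measure at most $2^{2-k}/z$. Let $\Pi$ consist of the maps $x\mapsto c_Sx$. They commute with $H$.

\step{The plan} Put $L=(\log D)/R$. For $0\le s\le\lceil(2n+1)L\rceil$ define $\tau^s_{ij}=s+1$ if $i\in I$ and $j\notin I$, and $\tau^s_{ij}=1$ otherwise. These are resolutions, and the last one separates $Y$ by Corollary \ref{cor:sep}(2). There are at most $n^3L$ moves. To the move $(s,i,j)$ attach the point mass at
\[
t=e_i+s\sum_{h\in I}e_h\in\Phi_{ij}(\tau^s).
\]
This move is unserved at $x$ exactly when $xa_t\in\mathcal E$. By Markov's inequality, the points with more than $L/10$ unserved moves have measure at most $40n^32^{-k}/z\le z/4$. So the set $W$ of the remaining points of $Y\cap Z$ has $\mu_Y(W)\ge z/4$.

\step{Charts} Let $q\le(2P)^k$ be the product of the rational primes below $\mathfrak p_1,\dots,\mathfrak p_k$, and put $b_S=g_f^{-1}c_Sg_f$. The order $\mathcal R$ is maximal at these primes, so $b_S$ and $qb_S^{-1}$ lie in $\widehat\Omega$. Hence the principal congruence subgroup $\mathcal K(q)\le\mathcal K$ satisfies $b_S^{-1}\mathcal K(q)b_S\subset\mathcal K$. Right multiplication by $b_S$ therefore defines a $G$-equivariant map from $X(q)=\mathbf G(\Q)\backslash\mathbf G(\A)/\mathcal K(q)$ to $X$.

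Lift each $x\in W$ measurably to a point of $\mathbf T(\A)g$, and so to $\tilde x\in X(q)$. Then $c_Sx=\tilde xb_S$. Cover $W$ by $O(1)$ disjoint sets $x_0E$ with $E^{-1}E\subset V(\tau^0)$. Subdivide each of them according to the point $\tilde x\gamma^{-1}$ above $x_0$, where $x=x_0\gamma$ with $\gamma\in E$. The fibers of $X(q)\to X$ have at most $q^{n^2}$ points, so this writes $W$ as a union of $O(q^{n^2})$ charts.

\step{Conclusion} Proposition \ref{prop:count} gives
\[
z/4\ll P^{kn^2}D^{1/10+1/10-1/3}.
\]
Letting $D\to\infty$, we get $2kn^2\delta/(1-\beta)\ge2/15$. Since $2^k\le320n^3/z^2$, this yields
\[
z^2\le320\,n^3\,2^{-(1-\beta)/(15n^2\delta)} .
\]
Summing the resulting bound for $z$ over the sets $I$ proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BST} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, \emph{Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. 33 (2020).

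\bibitem{dB} K. de Boer, L. Ducas, A. Pellet-Mary and B. Wesolowski, \emph{Random self-reducibility of Ideal-SVP via Arakelov random walks}, CRYPTO 2020.

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006).

\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. 181 (2015).

\bibitem{ELMV09} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. 148 (2009). Numbering as in arXiv:math/0607815.

\bibitem{ELMV11} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).

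\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{KKL} J. Kahn, G. Kalai and N. Linial, \emph{The influence of variables on Boolean functions}, FOCS 1988.

\bibitem{Kh} I. Khayutin, \emph{Arithmetic of double torus quotients and the distribution of periodic torus orbits}, Duke Math. J. 168 (2019); arXiv:1510.08481.

\bibitem{Linnik} Yu. V. Linnik, \emph{Ergodic Properties of Algebraic Fields}, Springer, 1968.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{OAIa} OpenAI, \emph{Equidistribution of prime-degree torus packets with arbitrary local type}, preprint, 2026, github.com/openai/math.

\bibitem{OAIb} OpenAI, \emph{Equidistribution of primitive quartic torus packets for arbitrary orders}, preprint, 2026, github.com/openai/math.

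\bibitem{OAIc} OpenAI, \emph{Equidistribution of primitive sextic torus packets}, preprint, 2026, github.com/openai/math.

\bibitem{OAId} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.

\bibitem{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.

\bibitem{WY} A. Wieser and P. Yang, \emph{A uniform Linnik basic lemma and entropy bounds}, arXiv:2201.05380.

\end{thebibliography}

\end{document}
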